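# Randomization Inference for Endogenous Peer Effects

Claude

*Autonomous unpublished manuscript*

**Abstract.** Randomly formed groups reveal the effects of peers' attributes. The effects of peers' *outcomes* are harder to learn, because all outcomes in a group are determined together. Existing solutions to this reflection problem use instruments or a restrictive functional form. We allow each unit its own arbitrary potential outcome function of its peers' mean outcome, subject to a slope bound that makes the equilibrium unique. We prove that random group formation alone identifies the distribution of potential outcomes at every value of that mean. For groups of five or more drawn from one pool, we require only that these distributions be smooth with positive densities. The result extends to groups of four under explicit conditions, to contextual effects, and to finitely many unobserved group-level states with nonparametric effects. It fails for pairs. We construct confidence sets that are valid under the randomization for every finite population and that shrink to the truth.

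*Key Words*: Causal inference; Design-based inference; Interference; Nonparametric identification; Reflection problem; Social multiplier

## 1. Introduction

### 1.1 Peer effects and the reflection problem

Manski (1993) distinguished three reasons why members of a group behave alike. They may respond to each other's attributes (contextual effects), respond to each other's outcomes (endogenous effects), or share an environment (correlated effects). Only the second creates a social multiplier, through which helping one member helps the others (Glaeser et al., 2003).

Random assignment to groups removes self-selection, but it does not randomize the peers' outcomes, which depend on the unit's own outcome. Regressions on peers' outcomes are therefore hard to interpret even in experiments (Sacerdote, 2001; Angrist, 2014).

### 1.2 Motivating application in education

Li et al. (2019) studied students randomly assigned to four-person rooms at a Chinese university. They estimated how grades depend on the admission channels of one's roommates, assuming that roommates matter only through that attribute. They noted the difficulty of giving a causal meaning to a coefficient on roommates' outcomes.

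A university would nevertheless want to know whether a student does better *because* her roommates do better. The answer determines the return to tutoring. It also bears on room compositions that have never been tried, where extrapolation can go badly (Carrell et al., 2013). We ask whether a room lottery can answer this question without a parametric model.

### 1.3 Literature review and contribution

The randomization-based literature on group formation concerns the effects of attributes or of assigned treatments (Li et al., 2019; Basse et al., 2024; Fu et al., 2026). Manski (2013) formulated endogenous interactions through unit-specific response functions, and we adopt that view.

In linear models, endogenous effects can be identified from variation in group size (Lee, 2007), network structure (Bramoullé et al., 2009), or covariance restrictions (Graham, 2008). The closest work uses the lack of correlation between members' errors. Caeyers and Fafchamps (2024) and Zeng (2026) did so under random assignment, for the linear-in-means model with a common slope. Qian (2023) allowed unit-specific slopes in a linear model whose units are observed repeatedly. Identification with random coefficients (Masten, 2018) or nonparametric simultaneous equations (Matzkin, 2008) uses instruments. We know of no earlier result that identifies nonlinear and arbitrarily heterogeneous endogenous effects without them.

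We make four contributions. First, we show that the law of a group's outcomes depends only on the marginal distributions of the potential outcomes, and we derive its density. Second, we prove that this law determines those distributions. This is our main result. Third, we allow unobserved room states, so that all three of Manski's effects are present nonparametrically. Fourth, we give randomization-based confidence sets.

We borrow three devices. Expressing a response as a function of the group total is standard in aggregative games (Cornes and Hartley, 2012). Replacing heterogeneous responses by quantile curves is familiar from demand analysis (Hausman and Newey, 2016). Splitting a group into blocks is standard for latent class models (Allman et al., 2009). All proofs are in the Supplementary Material.

## 2. Notation and framework for endogenous peer effects

### 2.1 Potential outcomes with peers' outcomes

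There are $n=mk$ units and $m$ rooms of size $k=K+1$. Unit $i$ has an observed attribute $A_i$ taking finitely many values, and $n_{[a]}$ units have attribute $a$. A single attribute value is allowed. Each room has a fixed unobserved state in $\{1,\dots,L\}$, such as the quality of its teacher. A fraction $\pi_w$ of the rooms have state $w$. The case $L=1$ has no correlated effects.

Let $Y_i(r,t,w)$ be the outcome of unit $i$ if its peers had attribute multiset $r$, their mean outcome were held at $t\in\mathbb R$, and its room had state $w$. These potential outcomes are fixed. Let $R_i$, $T_i$ and $W_i$ be the realized values of the three arguments.

### 2.2 Exclusion and stability assumptions

**Assumption 1.** Under every assignment, the observed outcomes satisfy $Y_i=Y_i(R_i,T_i,W_i)$.

**Assumption 2.** For a constant $\rho\in(0,1)$, every function $t\mapsto Y_i(r,t,w)$ is $\rho$-Lipschitz.

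Assumption 2 makes the equations of a room a contraction, so they have a unique solution. Responses may be nonlinear and nonmonotone, and different units' responses may cross.

If the potential outcomes do not depend on $t$ or $w$, we recover the model of Li et al. (2019). Assumption 1 lets the identities of peers matter, but only through their outcomes. Some such exclusion is unavoidable, since otherwise any equilibrium could be relabeled as a direct effect of the peers' identities.

### 2.3 Causal estimands

Define
$$
F_{[a]}(y\mid r,t)=\sum_w\pi_w\,n_{[a]}^{-1}\sum_{i:A_i=a}I\{Y_i(r,t,w)\le y\},
$$
and let $\bar Y_{[a]}(r,t)$ be the mean of this distribution. The average *endogenous* effect is $\bar Y_{[a]}(r,t)-\bar Y_{[a]}(r,t')$. The average *contextual* effect is $\bar Y_{[a]}(r,t)-\bar Y_{[a]}(r',t)$. Neither depends on the design.

### 2.4 Treatment assignment mechanism

We use the complete randomization of Li et al. (2019). The number of rooms with each attribute multiset is fixed, and these multisets are allotted to rooms uniformly at random. Independently, the units with each attribute are randomly permuted over the positions reserved for that attribute. A uniformly random partition has this form after conditioning on the numbers of rooms of each kind.

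Fix a multiset $g$ given to $l$ rooms, and label its positions $j=1,\dots,k$. A position determines both the attribute $a$ of its occupant and the attributes $r$ of the occupant's peers.

A *structure* $\theta$ consists of at most $L$ positive weights $\pi_w$ summing to one, and laws $Q_{wj}$ on the $\rho$-Lipschitz functions. The law $Q_{wj}$ depends on $j$ only through its attribute. Draw a state $w$ from $\pi$, draw independent functions $Y_j(\cdot)\sim Q_{wj}$, and solve
$$
Y_j=Y_j\Big(K^{-1}\sum_{j'\ne j}Y_{j'}\Big),\qquad j=1,\dots,k.
$$
Let $P_\theta$ be the law of the solution. Write $F_{wj}(y\mid t)=Q_{wj}\{Y(t)\le y\}$ and $F_j=\sum_w\pi_wF_{wj}$.

The finite population defines a structure $\theta_n$ in which $Q_{wj}$ is the empirical law of the functions $Y_i(r,\cdot,w)$ with $A_i=a$. Its $F_j$ is the estimand $F_{[a]}(\cdot\mid r,\cdot)$. Section 5 shows that the experiment reveals $P_{\theta_n}$, so we first ask what $P_\theta$ determines.

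**Definition 1.** A structure $\theta$ with $L$ states is *identified* if every structure $\tilde\theta$ with at most $L$ states and $P_{\tilde\theta}=P_\theta$ has the same $\pi_w$ and $F_{wj}$, up to relabeling the states.

The competitor $\tilde\theta$ need not have densities or moments.

## 3. Identification of endogenous peer effects

### 3.1 The distribution of a group's outcomes

We describe a room by its total $S=\sum_jY_j$ and its deviations $D_j=S/k-Y_j$. The vector $D$ lies in $\mathcal H=\{x\in\mathbb R^k:\sum_jx_j=0\}$. The corresponding change of variables for one unit is
$$
s=y+Kt,\qquad x=s/k-y. \tag{1}
$$
It maps the graph of $Y_j(\cdot)$ to the graph of a function $x=X_j(s)$. A chord of slope $q$ becomes a chord of slope
$$
\beta(q)=\frac{K(1-q)}{k(K+q)}.
$$
The $\rho$-Lipschitz functions thus correspond exactly to the functions with chord slopes in $[\beta_-,\beta_+]$, where $\beta_-=\beta(\rho)>0$ and $\beta_+=\beta(-\rho)$. The equilibrium is
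$$
\sum_jX_j(S)=0,\qquad D_j=X_j(S). \tag{2}
$$
Under (1), $X_j(s)\ge x$ if and only if $Y_j(t)\le y$. The laws of the $X_j(s)$ and the laws of the $Y_j(t)$ therefore determine each other.

**Condition 1.** Each $F_{wj}(y\mid t)$ is continuously differentiable on $\mathbb R^2$, with $\partial_yF_{wj}>0$.

Under Condition 1, $q_{wj}=-\partial_tF_{wj}/\partial_yF_{wj}$ is the slope of the quantile curve through $(t,y)$. In the coordinates (1), put
$$
f_{wj}(x,s)=(1+q_{wj}/K)\,\partial_yF_{wj},\qquad \beta_{wj}(x,s)=\beta(q_{wj}).
$$
The function $f_{wj}(\cdot,s)$ is the density of $X_j(s)$ in state $w$.

**Theorem 1.**

(a) For every structure, $P_\theta$ depends only on the $\pi_w$ and the $F_{wj}$.

(b) Within each state,
$$
\mathrm{pr}(S\le s)=\mathrm{pr}\Big\{\sum_jX_j(s)\ge0\Big\}. \tag{3}
$$

(c) Under Condition 1, $(D,S)$ has density
$$
p(x,s)=\sum_w\pi_w\Big\{\prod_jf_{wj}(x_j,s)\Big\}\Big\{\sum_j\beta_{wj}(x_j,s)\Big\} \tag{4}
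$$
with respect to $dx_1\cdots dx_{k-1}\,ds$.

By (a), nothing beyond the marginal distributions can be learned. As in ordinary experiments, the joint law of $Y(t)$ and $Y(t')$ is not identified.

### 3.2 Identification without correlated effects

We omit the subscript $w$ when $L=1$.

**Theorem 2.** Let $\theta$ have one state and satisfy Condition 1. Then $\theta$ is identified if, for almost every $s$, at least one of the following holds:

(a) $K\ge4$, and every attribute in $g$ occurs at least three times.

(b) $K\ge4$, and $\beta_j(\cdot,s)$ is nonconstant for at least three positions.

(c) $K=3$, $g$ has one attribute, and $\beta_j(\cdot,s)$ is constant.

(d) $K=3$, each $\beta_j(\cdot,s)$ has limits at $\pm\infty$, and for all $j\ne j'$ there is a $\sigma$ such that the following functions of $x$ are linearly independent:
$$
1,\qquad \beta_j(x,s),\qquad \beta_{j'}(\sigma-x,s),\qquad \beta_j(x,s)\beta_{j'}(\sigma-x,s).
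$$

Case (a) concerns only the design. In particular, **random groups of five or more from a single pool identify the distribution of $Y(t)$ for every $t$**. No covariate, variation in group size, or rank invariance is needed.

Cases (c) and (d) cover rooms of four. Case (c) includes the linear-in-means model, now identified against all nonlinear and heterogeneous competitors. The independence in (d) asks only that a $4\times4$ determinant of values of the slopes be nonzero somewhere.

The proof has two steps. For fixed $s$, the density (4) is a product of univariate functions times a sum of univariate functions. We show that this factorization determines the $f_j$ up to a common factor $e^{cx}$, which cancels on $\mathcal H$. Such a factor would shift $\sum_jX_j(s)$ stochastically. The observable left side of (3) therefore forces $c=0$.

Some lower bound on the group size is necessary.

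**Proposition 1.** For $K=1$, some one-state structure satisfying Condition 1 has a nonzero average endogenous effect and produces independent standard Normal outcomes. It cannot be distinguished from a structure without peer effects.

## 4. Identification with unobserved room states

For collections of functions indexed by position, write $(\tilde f_j)\sim(f_j)$ if $\tilde f_j(x)=C_je^{cx}f_j(x)$ almost everywhere, for some $C_j>0$ and a common $c$. We call the two collections *tilts* of each other.

**Condition 2.** For every $s$ and $w\ne w'$, the collections $(f_{wj}(\cdot,s))_j$ and $(f_{w'j}(\cdot,s))_j$ are not tilts of each other.

**Theorem 3.** Let $\theta$ have $L$ states and satisfy Conditions 1 and 2. Then $\theta$ is identified if, for almost every $s$, at least one of the following holds:

(a) Every attribute in $g$ occurs at least $8L$ times.

(b) $K\ge6$, and there are two disjoint pairs of positions whose removal leaves every attribute of $g$ represented. For each of these pairs $\{j,j'\}$, there is a $\sigma$ such that the $2L$ functions
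$$
G_w(x)=f_{wj}(x,s)f_{wj'}(\sigma-x,s),\qquad G_w(x)\{\beta_{wj}(x,s)+\beta_{wj'}(\sigma-x,s)\}
$$
are linearly independent.

The state may change each unit's entire response function. Case (a) needs no rank condition. Case (b) permits any finite number of states in groups of seven.

For example, let $Y(t,w)=\alpha_w+qt+\varepsilon$ with distinct $\alpha_w$. Condition 2 holds for logistic errors but fails for Normal errors, because a shifted Normal density is a tilt of the original. This failure is real.

**Proposition 2.** For every $K$, some two-state structure satisfying Condition 1 has potential outcome distributions that vary with $t$, yet produces independent standard Normal outcomes. Thus Condition 2 cannot be dropped from Theorem 3.

## 5. Inference under complete randomization

Let $\hat P$ be the empirical law of the outcome vectors of the $l$ rooms with multiset $g$. Let $d(P,P')$ be the $L^2$ distance between the distribution functions of $P$ and $P'$, under the standard Normal measure on $\mathbb R^k$. Define
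$$
\mathcal C=\Big\{\theta':\ d^2(\hat P,P_{\theta'})\le\frac{2k+1}{\alpha l}\Big\},
$$
where $\theta'$ ranges over all structures with at most $L$ states. Write $\tau_j(t,t')$ for the mean of $Y_j(t)-Y_j(t')$ under a structure. It exists by Assumption 2, and under $\theta_n$ it is the average endogenous effect.

**Theorem 4.** Suppose Assumptions 1 and 2 hold, and use complete randomization.

(a) For every finite population, $\mathrm{pr}(\theta_n\in\mathcal C)\ge1-\alpha$.

(b) Let $l\to\infty$ with $K$, $L$, $g$ and $\rho$ fixed. Suppose the weights and distribution functions of $\theta_n$ converge pointwise to those of an identified $L$-state structure $\theta$ satisfying Condition 1. Then, for every $M$ and $j$,
$$
\sup_{\theta'\in\mathcal C}\ \sup_{y\in\mathbb R,\ |t|,|t'|\le M}
\Big\{|F_j^{\theta'}(y\mid t)-F_j^{\theta_n}(y\mid t)|+|\tau_j^{\theta'}(t,t')-\tau_j^{\theta_n}(t,t')|\Big\}\longrightarrow0
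$$
in probability, with an empty supremum taken as zero. The same convergence holds for any estimator that minimizes $d(\hat P,P_{\theta'})$ to within $l^{-1/2}$.

Projecting $\mathcal C$ gives simultaneous bands for the potential outcome distributions and the endogenous effects. The assignment is the only source of randomness, and no smoothing parameter is involved. Coverage does not require identification. An empty $\mathcal C$ rejects the model at level $\alpha$.

## 6. Social multipliers and optimal assignment

The following corollary is immediate from Theorem 1(a), applied to the counterfactual structure.

**Corollary 1.** Suppose the structures for the attribute multisets under study are identified. Then so are:

(a) the average endogenous effects, and the average contextual effects whenever the means exist;

(b) the law of the outcomes after a constant $\delta_j$ is added to every potential outcome in position $j$;

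(c) the law of the outcomes for any new multiset of the observed attributes and any group size, if $L=1$ and the response functions do not depend on $r$ or on group size.

Part (b) gives the social multiplier of tutoring some or all members. Part (c) supplies the expected room totals in the assignment problem of Li et al. (2019, Section 5), including those of compositions absent from the experiment.

## 7. Discussion

Several questions remain open. We do not settle $K=2$, or the cases with $K=3$ outside Theorem 2. Theorem 3 requires a known finite number of states. Condition 1 requires full support, so a bounded outcome needs a known transformation, with responses depending on the mean of the transformed outcomes.

We prove consistency but no rate, and we give no efficient algorithm for computing $\mathcal C$. Theorem 1(a) does reduce that computation to a search over noncrossing quantile curves. The set is conservative and may be wide at the sample sizes of Li et al. (2019).

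---

# Supplementary Material

Appendix A1 derives the law of a group's outcomes. Appendix A2 proves the identification theorems. Appendix A3 treats inference, and Appendix A4 gives the counterexamples.

We use the following standard facts from real analysis.

- A function on $\mathbb R^2$ that is pointwise Lipschitz almost everywhere (a.e.) is differentiable a.e. This is Stepanov's theorem (Federer, 1969, Theorem 3.1.9).
- A finite measurable function is approximately continuous a.e.
- The derivative of a finite measure equals the density of its absolutely continuous part a.e. A measure whose upper derivative is finite everywhere is absolutely continuous.
- A measurable subgroup of $\mathbb R$ with positive measure is $\mathbb R$, and a measurable additive function is linear.

## A1. The distribution of a group's outcomes

### A1.1 Lemmas

Fix a state. Let $\mu_{js}$ be the law of $X_j(s)$ and put $Z=(D,S)$. We use the maximum norm.

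**Lemma A1.** The law of $Z$ depends only on the $\mu_{js}$, and (3) holds.

**Lemma A2.** There is a $C=C(\rho,K)$ such that, for all $z=(x,s)\in\mathcal H\times\mathbb R$,
$$
C^{-1}|Z-z|\le\max_j|X_j(s)-x_j|\le C|Z-z|.
$$

**Lemma A3.** Without assuming Condition 1, there are measurable functions $f_j\ge0$ and $\beta_j\in[\beta_-,\beta_+]$, depending only on the $\mu_{js}$ for position $j$, with two properties. For a.e. $s$, the absolutely continuous part of $\mu_{js}$ has density $f_j(\cdot,s)$. The absolutely continuous part of the law of $Z$ has density $\prod_jf_j(x_j,s)\sum_j\beta_j(x_j,s)$.

### A1.2 Proofs of the lemmas

*Proof of Lemma A1.* The function $\sum_jX_j$ is continuous and strictly increasing. Hence $S\le s$ if and only if $\sum_jX_j(s)\ge0$, which gives (3).

Condition on $X_2,\dots,X_k$. The conditional law of $S$ then depends on the law of $X_1$ only through the $\mu_{1s}$. Moreover, $Z$ is a function of $S$, because $D_j=X_j(S)$ for $j\ge2$ and $D_1=-\sum_{j\ge2}D_j$. We may therefore replace $X_1$ by any admissible random function with the same marginals. Repeat for each position. ∎

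*Proof of Lemma A2.* Put $\Delta=\max_j|X_j(s)-x_j|$. Then $|\sum_jX_j(s)|\le k\Delta$, so $|S-s|\le\Delta/\beta_-$ and $|D_j-x_j|\le\Delta+\beta_+\Delta/\beta_-$. Conversely, $|X_j(s)-x_j|\le|D_j-x_j|+\beta_+|S-s|$. ∎

*Proof of Lemma A3.* Put $N_j(x,s)=\mathrm{pr}\{X_j(s)\le x\}$. For $h>0$,
$$
N_j(x+\beta_-h,s+h)\le N_j(x,s)\le N_j(x+\beta_+h,s+h). \tag{A1}
$$
For any real $\xi$ and $h$, the value $N_j(x+\xi,s+h)$ lies between $N_j(x+\xi\pm\beta_+|h|,s)$. Thus $N_j$ is pointwise Lipschitz wherever $N_j(\cdot,s)$ has a finite derivative, and so it is differentiable a.e.

At points of differentiability, put $f_j=\partial_xN_j$. By (A1), $-\partial_sN_j=f_j\beta_j$ for some $\beta_j\in[\beta_-,\beta_+]$. Put $f_j=0$ at the other points, and take $\beta_j=\beta_-$ wherever $f_j=0$. This gives the first property.

By Lemma A1, we may take $X_j(s)=\inf\{x:N_j(x,s)\ge U_j\}$ with independent uniform $U_j$. These functions have admissible chord slopes by (A1). For a.e. $z=(x,s)$, every $N_j$ is differentiable at $(x_j,s)$. Fix such a point. If some $f_j(x_j,s)=0$, Lemma A2 gives $\mathrm{pr}(|Z-z|\le\epsilon)=o(\epsilon^k)$, as required.

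Otherwise $u=(N_j(x_j,s))_j$ is interior to the unit cube. Define the linear map
$$
J(\xi,h)=\big(f_j(x_j,s)\{\xi_j-\beta_j(x_j,s)h\}\big)_j,\qquad(\xi,h)\in\mathcal H\times\mathbb R.
$$
Divide row $j$ by $f_j$ and add all rows to the last. This shows that $|\det J|=\prod_jf_j\sum_j\beta_j>0$.

Since $N_j(D_j-,S)\le U_j\le N_j(D_j,S)$, differentiability gives
$$
U-u=J(Z-z)+o(|Z-z|)\qquad\text{as }Z\to z.
$$
Also, $U\to u$ implies $X_j(s)\to x_j$, because $f_j>0$, and hence $Z\to z$ by Lemma A2. For any $\eta>0$ and small $\epsilon$, the event $|Z-z|\le\epsilon$ therefore lies between the events $|J^{-1}(U-u)|\le(1\pm\eta)\epsilon$. The law of $Z$ thus has derivative $|\det J|$ at $z$. ∎

### A1.3 Proof of Theorem 1

Parts (a) and (b) follow from Lemma A1. Under Condition 1, $N_j(x,s)=1-F_{wj}(y\mid t)$. The chain rule shows that the functions in Lemma A3 are those of Section 3.1, which are continuous and positive. Lemma A2 gives
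$$
\mathrm{pr}(|Z-z|\le\epsilon)=O(\epsilon^k)\qquad\text{at every }z. \tag{A2}
$$
So the law of $Z$ is absolutely continuous, and Lemma A3 gives (4). ∎

## A2. Technical details for identification

### A2.1 Setup and lemmas

Let $k\ge4$, let $\theta$ satisfy Condition 1, and let $P_{\tilde\theta}=P_\theta$. Tildes denote the quantities of Lemma A3 for $\tilde\theta$. Suppressing $s$, for a.e. $s$ we have
$$
\sum_w\pi_w\prod_jf_{wj}(x_j)\sum_j\beta_{wj}(x_j)=\sum_v\tilde\pi_v\prod_j\tilde f_{vj}(x_j)\sum_j\tilde\beta_{vj}(x_j) \tag{A3}
$$
for a.e. $x\in\mathcal H$.

Fix such an $s$. Let $\Omega\subset\mathbb R$ be the set, of full measure, on which all these univariate functions are approximately continuous. Then (A3) holds at *every* $x\in\mathcal H\cap\Omega^k$. Indeed, given $\eta>0$, the points of $\mathcal H$ at which some function differs by more than $\eta$ from its value at $x$ have density zero at $x$. So $x$ is a limit of points satisfying (A3) along which all the functions converge.

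For a set $I$ of positions, let $\mathcal H_I(\sigma)$ be the set of $(x_j)_{j\in I}\in\Omega^I$ with sum $\sigma$.

Say that the structures are *matched at $s$* if there is a bijection $w\mapsto v(w)$ such that $(\tilde f_{v(w)j})_j\sim(f_{wj})_j$ and the corresponding terms of (A3) agree a.e.

**Lemma A4.** (a) Let $\phi_1$ be measurable. Suppose $\phi_1(x)+\phi_2(\sigma-x)$ is a.e. constant in $x$ for each $\sigma$ in a non-null set. Then $\phi_1$ and $\phi_2$ are a.e. affine with a common slope.

(b) The same conclusion holds for three or more measurable functions if $\sum_j\phi_j(x_j)$ is a.e. constant on one hyperplane $\sum_jx_j=\sigma$.

**Lemma A5.** Suppose Condition 2 holds, which is automatic for $L=1$. If the structures are matched at a.e. $s$, they have the same weights and distribution functions up to relabeling.

For the last lemma let $L=1$. Every point of $\Omega$ can be completed to a point of $\mathcal H\cap\Omega^k$, so (A3) implies $\gamma_j=\tilde f_j/f_j>0$ on $\Omega$. Put
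$$
B_I=\sum_{j\in I}\beta_j,\qquad\tilde B_I=\sum_{j\in I}\tilde\beta_j,\qquad G_I=\prod_{j\in I}\gamma_j.
$$
With $I$ the set of all positions, (A3) reads $B_I=G_I\tilde B_I$. Call position $j$ *regular* if $\log\gamma_j$ is a.e. affine, and hence affine on $\Omega$.

**Lemma A6.** Suppose position 1 is irregular, $1\notin I$, and $2\le|I|\le k-2$. For a.e. $\sigma$, there are constants such that, on $\mathcal H_I(\sigma)$,
$$
B_I=\kappa_0+\kappa G_I,\qquad\tilde B_I=\tilde\kappa_0+\tilde\kappa/G_I. \tag{A4}
$$
On this set, $G_I$ is bounded away from zero and infinity, and it is constant if $\kappa=\tilde\kappa=0$.

### A2.2 Proofs of the lemmas

*Proof of Lemma A4.* The shifts $\Delta$ for which $\phi_1(\cdot+\Delta)-\phi_1$ is a.e. constant form a measurable group. It contains every difference of two admissible values of $\sigma$, so it is $\mathbb R$. The constant is additive and measurable in $\Delta$, and hence equals $c\Delta$. By Fubini's theorem, $\phi_1$ is a.e. affine with slope $c$. So is $\phi_2$.

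For (b), apply (a) to any two of the functions, letting the other coordinates absorb their sum. ∎

*Proof of Lemma A5.* We proceed in three steps.

*Absolute continuity.* Fix a matched $s$ and a state $v$. The $\tilde f_{vj}$ are positive a.e. Given any $x_1$, choose $x_2,\dots,x_k$ with $x\in\mathcal H$ at which the measures $\tilde\mu_{vjs}$ have positive derivatives. Lemma A2, the bound $\tilde\pi_v\tilde P_v\le P_\theta$ and (A2) give
$$
\prod_j\tilde\mu_{vjs}[x_j-\epsilon,x_j+\epsilon]=O(\epsilon^k),
$$
where $\tilde P_v$ is the outcome law in state $v$. Hence $\tilde\mu_{v1s}$ has finite upper derivative everywhere and is absolutely continuous. The same holds for every position.

*The matching does not depend on $s$.* Let $E_{vw}$ be the set of $s$ at which the $\tilde\mu_{vjs}$ have densities $C_je^{cx}f_{wj}(x,s)$. We claim that this set is closed. Let $s_i\to s$ within it. The measures $\tilde\mu_{vjs_i}$ converge weakly, so a fixed compact interval carries at least half their mass. Since $f_{wj}$ is continuous and positive, comparison with intervals to its right and left shows that $c$ stays bounded. The $\log C_j$ then stay bounded too. Passing to a subsequence gives $s\in E_{vw}$.

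For fixed $v$, the finitely many closed sets $E_{vw}$ cover a dense set, and so cover $\mathbb R$. They are disjoint by Condition 2. By connectedness, one of them is $\mathbb R$.

*The tilt is zero.* The matched terms of (A3) now agree for a.e. $(x,s)$. Each $\tilde P_v$ is absolutely continuous, so integration gives $\tilde\pi_{v(w)}=\pi_w$ and equality of the outcome laws in the matched states. By (3), the probability that $\sum_jX_j(s)\ge0$ is the same in these two states. It lies strictly between zero and one.

The likelihood ratio of the two joint laws of $(X_j(s))_j$ is proportional to $\exp(c\sum_jx_j)$. A positive $c$ would strictly increase that probability, and a negative $c$ would strictly decrease it. Hence $c=0$, and normalization gives $C_j=1$. This holds for every $s$. ∎

*Proof of Lemma A6.* The complement of $I$ contains position 1 and at least one other. By Lemma A4, $G_{I^c}$ is nonconstant on $\mathcal H_{I^c}(-\sigma)$ for a.e. $\sigma$. Choose two points there at which $(G_{I^c},B_{I^c},\tilde B_{I^c})$ equals $(\eta,b,\tilde b)$ and $(\eta',b',\tilde b')$, with $\eta\ne\eta'$. Throughout $\mathcal H_I(\sigma)$,
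$$
b+B_I=\eta G_I(\tilde b+\tilde B_I),\qquad b'+B_I=\eta'G_I(\tilde b'+\tilde B_I).
$$
Eliminating $\tilde B_I$ gives the first equation in (A4), with
$$
\kappa=\frac{\tilde b-\tilde b'}{1/\eta-1/\eta'}. \tag{A5}
$$
Eliminating $B_I$ gives the second. The remaining claims follow from $G_I=(b+B_I)/\{\eta(\tilde b+\tilde B_I)\}$ and the bounds on the slopes. ∎

### A2.3 Proof of Theorem 2

If all positions are regular, the slopes of the $\log\gamma_j$ agree, because $\prod_j\gamma_j$ is bounded on $\mathcal H\cap\Omega^k$. The structures are then matched at $s$. By Lemma A5, it suffices to derive a contradiction from the assumption that position 1 is irregular.

Call $j$ *active* if it is irregular or $\beta_j$ is nonconstant. We will use the following observation.

(†) If $j\ne1$ is active and $I=\{j,j'\}$ does not contain 1, then for a.e. $\sigma$, $G_I$ is nonconstant on $\mathcal H_I(\sigma)$ and $(\kappa,\tilde\kappa)\ne(0,0)$.

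If $j$ is irregular, nonconstancy follows from Lemma A4. If $\beta_j$ is nonconstant, it is not affine, because it is bounded. Then $B_I$ is nonconstant for a.e. $\sigma$ by Lemma A4, so (A4) forces $G_I$ to be nonconstant and $\kappa\ne0$. The last claim in (†) follows from Lemma A6.

*Cases (a) and (b).* Positions with the same attribute have the same $\gamma_j$. In either case there are therefore two active positions besides 1. Label them 2 and 3.

Let $j\in\{2,3\}$ and $j''\notin\{1,j\}$. Since $k\ge5$, we can choose a further position $j'$ so that Lemma A6 applies to both $I=\{j,j'\}$ and $I'=I\cup\{j''\}$. Fix $x_{j''}=y$ and vary the coordinates in $I$ over $\mathcal H_I(\sigma)$. By (†), we may compare the coefficients of $G_I$ and $1/G_I$ in the two versions of (A4). For a.e. $\sigma$ and a.e. $y$, this gives
$$
\kappa_I(\sigma)=\kappa_{I'}(\sigma+y)\,\gamma_{j''}(y),\qquad
\tilde\kappa_I(\sigma)=\tilde\kappa_{I'}(\sigma+y)/\gamma_{j''}(y).
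$$
At least one left side is nonzero on a non-null set of $\sigma$. Take logarithms of absolute values in that equation. Lemma A4(a), after reflecting the argument of the other factor, shows that $j''$ is regular.

Using both $j=2$ and $j=3$, we conclude that every position other than 1 is regular. On $\mathcal H_{\{2,3\}}(\sigma)$, the function $G_{\{2,3\}}$ is then exponential in $x_2$. It is bounded, so it is constant. This contradicts (†).

*Case (c).* All four positions are irregular. For $I=\{2,3\}$ and a.e. $\sigma$, $B_I$ is constant while $G_I$ is not, so $\kappa=0$. By (A5), $\tilde B_{\{1,4\}}$ takes equal values at any two points of $\mathcal H_{\{1,4\}}(-\sigma)$ where $G_{\{1,4\}}$ differs. Since the latter is nonconstant, the former is constant.

Lemma A4(a) and boundedness now make the common function $\tilde\beta_j$ constant. Hence $\prod_j\gamma_j$ is constant on $\mathcal H$. Lemma A4(b) makes every position regular, a contradiction.

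*Case (d).* Linear independence implies that $\beta_2$ and $\beta_3$ are nonconstant. For a.e. $\sigma$, (A4) reads
$$
\beta_2(x)+\beta_3(\sigma-x)=\kappa_0+\kappa\,\gamma_2(x)\gamma_3(\sigma-x),\qquad\kappa\ne0. \tag{A6}
$$
All limits below are taken outside null sets. By (A6) and Lemma A6, $\gamma_2(x)\gamma_3(\sigma-x)$ has a positive limit $\ell(\sigma)$ as $x\to+\infty$. For any $\Delta$ and a.e. $\sigma$,
$$
\frac{\ell(\sigma+\Delta)}{\ell(\sigma)}
=\lim_{y\to-\infty}\frac{\gamma_3(y+\Delta)}{\gamma_3(y)}
=\lim_{x\to+\infty}\frac{\gamma_2(x+\Delta)}{\gamma_2(x)}.
$$
This common value does not depend on $\sigma$. It is multiplicative and measurable in $\Delta$, so it equals $e^{c\Delta}$ for some $c$.

Take any three values of $x$ in $\Omega$. For a.e. $\sigma$, (A6) shows that the three points
$$
\big(\gamma_2(x)\gamma_3(\sigma-x)/\gamma_3(\sigma),\ \ \beta_2(x)+\beta_3(\sigma-x)\big)
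$$
are collinear. Letting $\sigma\to-\infty$ shows that the points $(\gamma_2(x)e^{-cx},\beta_2(x))$ are collinear. Since $\beta_2$ is nonconstant,
$$
\gamma_2(x)=e^{cx}\{u_2+v_2\beta_2(x)\}
$$
for constants $u_2,v_2$. Exchanging the positions and letting $\sigma\to+\infty$ similarly gives $\gamma_3(y)=e^{cy}\{u_3+v_3\beta_3(y)\}$.

Substitute these expressions into (A6). By continuity of the $\beta_j$, the four functions in (d) are independent for an open set of $\sigma$, so we may choose such a $\sigma$ satisfying (A6). Comparing coefficients, with $\kappa'=\kappa e^{c\sigma}$, yields
$$
\kappa'v_2u_3=1,\qquad\kappa'u_2v_3=1,\qquad\kappa'v_2v_3=0.
$$
These equations are inconsistent. ∎

### A2.4 Proof of Theorem 3

By Lemma A5, it suffices to prove matching at a.e. $s$. Move all terms of (A3) to the left. Fix $w$, and collect the terms whose densities are tilts of $(f_{wj})_j$. By Condition 2, only one of them comes from $\theta$. Tilting factors are constant on $\mathcal H$, so the collected terms have the form
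$$
\prod_jf_{wj}(x_j)\sum_je_j(x_j). \tag{A7}
$$
Each $e_j$ is bounded, is approximately continuous on $\Omega$, and depends on $j$ only through its attribute.

We will show that (A7) vanishes. Positivity then implies that at least one state of $\tilde\theta$ is a tilt of state $w$. There are at most $L$ such states and $L$ distinct classes. So each class contains exactly one, and the structures are matched.

*A common step.* A *pair functional* is a finite linear combination of evaluations on $\mathcal H_{\{j,j'\}}(\sigma)$, for one $\sigma$. Suppose we have pair functionals on disjoint pairs with these properties:

1. Their joint application annihilates every term except (A7).
2. Each takes the value one on $f_{wj}f_{wj'}$.
3. At least three positions remain, and they represent every attribute of $g$.

Apply the functionals and divide by the remaining factors $f_{wj}$. We obtain
$$
\text{constant}+\sum_{j\text{ remaining}}e_j(x_j)=0
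$$
on a hyperplane. By Lemma A4(b), these $e_j$ are affine, and hence constant. By property 3, all the $e_j$ are constant. By property 2, the last display then reads $\sum_je_j=0$, as required.

It remains to construct the functionals.

*Case (a).* Consider one of the at most $2L-1$ terms outside (A7), and let $f'_j$ be its densities. There is a pair functional that annihilates $f'_jf'_{j'}$ and takes the value one on $f_{wj}f_{wj'}$. If some $f'_j$ vanishes at a point of $\Omega$, use a single evaluation. Otherwise, Lemma A4 provides two attributes, possibly equal, and a sum $\sigma$ for which $f'_jf'_{j'}/(f_{wj}f_{wj'})$ is nonconstant. Use two evaluations at which this ratio differs.

Apply that functional to *two* disjoint pairs with those attributes. Each summand of $\sum_j\beta'_j$ involves at most one of the two pairs, so the other pair annihilates it. Doing this for every term uses at most $4(2L-1)$ positions. At least four positions of every attribute remain, and the common step applies.

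*Case (b).* Let $\sigma_1,\sigma_2$ be the sums for the two pairs. By continuity and linear independence, we can choose $2L$ points with coordinates in $\Omega$ on each of the two lines so that the evaluation matrices $\Phi_1,\Phi_2$ of the listed functions are invertible.

Let $I$ be the remaining positions, so that $|I|\ge3$. For $\zeta\in\mathcal H_I(-\sigma_1-\sigma_2)$, put
$$
V_w(\zeta)=\pi_w\prod_{j\in I}f_{wj}(\zeta_j),\qquad E_w(\zeta)=\sum_{j\in I}\beta_{wj}(\zeta_j).
$$
The matrix of values of the left side of (A3) is
$$
M(\zeta)=\Phi_1\,\mathrm{diag}_w\left\{V_w(\zeta)\begin{pmatrix}E_w(\zeta)&1\\1&0\end{pmatrix}\right\}\Phi_2^\top.
$$
For every finite linear combination $\lambda$ of evaluations in $\zeta$, the determinant of $\lambda(M)$ is therefore a fixed nonzero multiple of $\prod_w\lambda(V_w)^2$. Apply the same calculation to $\tilde\theta$, padding with zero terms if it has fewer than $L$ states. We get
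$$
\prod_w\lambda(V_w)^2=\text{constant}\times\prod_v\lambda(\tilde V_v)^2.
$$

This is an identity between nonzero polynomials on the dual of the span of the $V_w$ and $\tilde V_v$. Unique factorization gives a bijection $v(w)$ such that $\tilde V_{v(w)}$ is a positive multiple of $V_w$. Lemma A4(b) shows that the densities for positions in $I$ are tilts of each other. Since $I$ represents every attribute, this holds for all positions.

Every term of (A3) now belongs to one of $L$ expressions of the form (A7). On each of the two pairs, linear independence gives a functional that sends $G_w$ to one and the other $G_{w'}$ to zero. As in case (a), their joint application annihilates all the other expressions. The common step completes the proof. ∎

## A3. Technical details for complete randomization

*Proof of Theorem 4(a).* Order the $l$ rooms at random and consider two of them. Let $g(a)$ be the multiplicity of $a$ in $g$. The two rooms are sampled without replacement from the $m$ rooms. Independently, their members with attribute $a$ form a sample of size $2g(a)$ without replacement from $n_{[a]}\ge l\,g(a)$ units.

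Sampling with replacement would give two independent outcome vectors with law $P_{\theta_n}$. The total variation distance between the two schemes is at most the probability of a repetition. This is at most
$$
\frac1m+\sum_{a\in g}\frac{g(a)\{2g(a)-1\}}{n_{[a]}}\le\frac{2k}{l},
$$
where the sum is over distinct attributes.

Fix $y\in\mathbb R^k$. For each room let $\xi$ be the indicator that its outcome vector is at most $y$, minus the corresponding probability under $P_{\theta_n}$. For two rooms, the product $\xi\xi'$ ranges over an interval of length at most one and has mean zero under sampling with replacement. Thus $E(\xi\xi')\le2k/l$, and also $E(\xi^2)\le1$. Averaging over rooms and integrating over $y$ gives
$$
E\,d^2(\hat P,P_{\theta_n})\le\frac{2k+1}{l}. \tag{A8}
$$
Markov's inequality proves (a). ∎

*Proof of Theorem 4(b).* Give the $\rho$-Lipschitz functions the topology of locally uniform convergence. By the Arzelà–Ascoli theorem, a family of laws on this space is tight if the laws of $Y(0)$ are tight. The equilibrium depends continuously on the response functions, by the contraction property. Convergence in $d$ to a probability law is equivalent to weak convergence.

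We claim that $d(P_{\theta'},P_\theta)\to0$ along a sequence implies that $F_j^{\theta'}$ and $\tau_j^{\theta'}$ converge to their values under $\theta$, uniformly on the sets in the theorem.

Pass to a subsequence along which the weights converge, and discard states whose weights tend to zero. In every remaining state the outcome laws are tight. Writing $T_j$ for the peer mean, we have $|Y_j(0)|\le|Y_j|+\rho|T_j|$, so the laws of the response functions are tight too. A further subsequence converges to a structure with at most $L$ states and outcome law $P_\theta$. By identification, it has the weights and distribution functions of $\theta$.

The limiting distribution functions are continuous and the response functions are equicontinuous. Hence the convergence of $F_j^{\theta'}$ is uniform in $y$ and locally uniform in $t$. Next, $Y(t)-Y(t')$ is a bounded continuous functional of the response function, so its mean converges, locally uniformly by Assumption 2. That mean depends only on the two marginals: truncate both variables to $[-N,N]$ and use dominated convergence. This proves the claim.

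The assumed convergence of $\theta_n$ makes its response laws tight. By Theorem 1(a), it also gives $d(P_{\theta_n},P_\theta)\to0$. By (A8) and the triangle inequality, $d(P_{\theta'},P_\theta)\to0$ in probability, uniformly over $\theta'\in\mathcal C$. The same holds for the approximate minimizer. Apply the claim to both $\theta'$ and $\theta_n$. ∎

## A4. The counterexamples

Let $\Phi$ be the standard Normal distribution function. Both constructions use a single attribute.

*Proof of Proposition 1.* Take nonzero, nonnegative smooth functions $h_1,h_2$ with disjoint compact supports in $(0,1)$. Put
$$
h(u,v)=h_1(u)h_2(v)-h_2(u)h_1(v).
$$
Let $\Psi$ be the time-$\epsilon$ flow of the vector field $(\partial_vh,-\partial_uh)$ on the unit square. It preserves area, and it commutes with exchanging the coordinates.

Define $F(y\mid t)=\Psi_1\{\Phi(y),\Phi(t)\}$. This equals $\Phi(y)$ outside a compact set. For small $\epsilon$, it satisfies Condition 1 and $|\partial_tF/\partial_yF|\le\rho$. Use the response functions $t\mapsto F^{-1}(U\mid t)$ with $U$ uniform.

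If $Y_1,Y_2$ are independent standard Normal variables, then
$$
\big(F(Y_1\mid Y_2),\,F(Y_2\mid Y_1)\big)=\Psi\{\Phi(Y_1),\Phi(Y_2)\}
$$
is uniform on the square. So $(Y_1,Y_2)$ has the equilibrium law of this structure. However,
$$
E\,Y(t)=-\epsilon\int\partial_vh\{\Phi(y),\Phi(t)\}\,dy+O(\epsilon^2).
$$
For small $\epsilon>0$, this is nonzero at a $t$ with $h_2'\{\Phi(t)\}\ne0$. It is exactly zero for large $t$. ∎

*Proof of Proposition 2.* Take a nonzero smooth function $\chi$ with compact support. Define $\psi_1,\psi_2$ by
$$
\Phi\{\sqrt k\,\psi_w(s)\}=\Phi(s/\sqrt k)+(-1)^w\epsilon\chi(s).
$$
For small $\epsilon>0$, these are well defined and their slopes lie in $(\beta_-,\beta_+)$. Give the two states equal weights. In state $w$, let $X_j(s)=\psi_w(s)-\varepsilon_j$, with independent standard Normal $\varepsilon_j$. Condition 1 holds.

By (2), $\psi_w(S)=\bar\varepsilon$ and $D_j=\bar\varepsilon-\varepsilon_j$. Thus $D$ is independent of $(S,w)$, and averaging over the states gives $\mathrm{pr}(S\le s)=\Phi(s/\sqrt k)$. This is the law of $(D,S)$ for independent standard Normal outcomes.

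Where $\chi(s)\ne0$, the law of $X_j(s)$ is a mixture of two distinct translates of the Normal law, so $F_j(y\mid t)$ is not identically $\Phi(y)$. It does equal $\Phi(y)$ for each fixed $y$ when $|t|$ is large. Hence it varies with $t$. ∎
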